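\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IM}{\mathbb{M}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pa}{/\!/}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Id}{\mathrm{d}}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Wilson loops of non-Abelian lattice gauge theories at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Viewing Wilson loops as matrix elements of a covariant Feynman-Kac semigroup, we compute their expectations to leading order at weak coupling, for every compact connected gauge group on $\IZ^d$, $d\geq4$. This solves a problem of Chatterjee for rectangles and, more generally, for loops drawn on a coarse grid. We also determine the joint limit law of the holonomies.
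\end{abstract}

\section{Introduction}

Wilson loops in weakly coupled four-dimensional lattice gauge theory are by now well understood when the gauge group is \emph{finite}. Chatterjee \cite{Ch} computed their expectations to leading order for the group $\IZ_2$, as the inverse coupling $\beta$ and the loop $\gamma$ grow together. Forsstr\"om, Lenells and Viklund \cite{FLV} treated finite Abelian groups, and Cao \cite{Cao} general finite groups. The mechanism in these papers is that the curvature vanishes outside a dilute gas of vortices. For $U(1)$ this is no longer true, but duality is available \cite{Guth,FS}. For the Villain action, Garban and Sep\'ulveda \cite{GS} obtained the corresponding formula, which is nontrivial when the length $|\gamma|$ is of order $\beta$.

Neither tool exists for a non-Abelian Lie group. The problem of proving such a result for $SU(2)$ or $SU(3)$ is posed in \cite[Section 1.2]{Ch}, and the obstruction is discussed in \cite[Section 1.2]{Cao}. The closest results for these groups that we know of are the perimeter upper bound of Simon and Yaffe \cite{SY} and the area lower bound of Seiler \cite{Se}. For a square of side $\beta$, the latter is only of size $\e^{-C\beta}$. The renormalization group program of Ba{\l}aban \cite{Bal} is directed at the continuum limit, a construction of which has recently been announced (see the discussion in \cite{BCHZ}). We make no use of these works.

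Our approach has a parallel in a different area. For a Hermitian vector bundle with a unitary connection over a graph, G\"uneysu, Milatovic and Truc \cite{GMT} represent the covariant Schr\"odinger semigroup as the expectation of a path ordered exponential of the potential times the parallel transport along a Markov process. They deduce that a scalar lower bound on the matrix potential dominates the semigroup. We write a formula of the same type for the process of time slices of the gauge field. A rectangular Wilson loop is then a matrix element of a covariant semigroup. Averaging the parallel transport over nearby variables produces a matrix potential, and domination gives a sharp upper bound. The quadratic form of the semigroup gives the matching lower bound.

\emph{Our main result, Theorem \ref{main}, identifies the limit law of the gauge field at the scale $\beta$:} up to a gauge transformation, the holonomies along the sides of a coarse grid become independent and have heat kernel distributions. As an application (Theorem \ref{wilson}), for $SU(N)$ on $\IZ^4$ and rectangles $\gamma$ whose side lengths tend to infinity with $\beta$ in an arbitrary way, one has in infinite volume
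\[
\IE\Big[\frac1N\tr U_\gamma\Big]=\exp\Big(-\kappa\,\frac{N^2-1}{2N}\,\frac{|\gamma|}{\beta}\Big)+o(1),\qquad \kappa=0.2527\ldots.
\]
The exponent is the one predicted by lowest order perturbation theory.

Several further ingredients have earlier sources. Positivity of the transfer operator goes back to \cite{Lu,OS}, and its use for lower bounds on Wilson loops to \cite{Se}. Integrating out the variables along the loop is the method of \cite{SY}. Lemma \ref{gd} is a nonlinear form of the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}. Averages of holonomies over random paths with few intersections were used for other purposes in \cite{AMMSS,GSp}.

The paper is organized as follows. Sections \ref{setting} and \ref{grids} introduce the model and the loops. Section \ref{semi} contains the Feynman-Kac formula and the domination estimate, Section \ref{limit} the main theorem, and Section \ref{appl} its application to Wilson loops. The proofs occupy Section \ref{proofs}. Facts on the transfer operator and on random paths are proved in the appendix.

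\section{Main results}

\subsection{Setting}\label{setting}

Let $d\geq4$, and let $G\subset U(N)$ be a compact connected Lie group of positive dimension with Lie algebra $\mathfrak g$. We regard the complex $N\times N$ matrices as a real Euclidean space $\IM$ with $(A,B):=\re\tr A^*B$, and write $\|\cdot\|$ for operator norms. Let $(T_a)$ be an orthonormal basis of $\mathfrak g$. For an irreducible unitary representation $\pi$ of $G$ define $c_\pi$ by
\[
-\sum_a\pi(T_a)^2=c_\pi\mathbf 1.
\]
Then $c_\pi>0$ unless $\pi$ is trivial. The \emph{heat kernel} $p_t$ is the probability measure on $G$ with $\int\pi\,\Id p_t=\e^{-c_\pi t/2}\mathbf 1$ for all $\pi$.

A configuration assigns $U_e\in G$ to each oriented edge, reversed edges carrying inverse elements. The holonomy of a path $\gamma=e_1\cdots e_j$ is $U_\gamma:=U_{e_1}\cdots U_{e_j}$. On the torus $(\IZ/L\IZ)^d$ consider the probability measure proportional to
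\[
\exp\Big(\beta\sum_{p}\re\tr U_{\partial p}\Big)\prod_e\Id U_e ,
\]
where $p$ runs over the plaquettes and $\Id U_e$ is Haar measure. Let $\mu_\beta$ be any subsequential weak limit as $L\to\infty$, with expectation $\IE$. It is a Gibbs state, invariant under gauge transformations and all lattice symmetries. We put
\[
\kappa:=\int_{[-\pi,\pi]^{d-1}}\frac{1}{\sum_i(2-2\cos\theta_i)}\,\frac{\Id\theta}{(2\pi)^{d-1}}.
\]
This is the effective resistance from $0$ to infinity in $\IZ^{d-1}$.

All limits below are taken along a sequence $\beta\to\infty$. The states $\mu_\beta$ and the geometric data may vary arbitrarily along the sequence, subject to the stated conditions, so that all $o(1)$ terms are uniform. The letter $K$ denotes an arbitrary fixed constant. Constants $C$ depend only on $G$, $d$, $K$ and on the indicated parameters.

\subsection{Grids and loops}\label{grids}

\begin{Definition}
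(i) For $k\geq2$, a \emph{$k$-grid} is a product of $d$ subsets of $\IZ$ with $k$ elements each. Its \emph{sides} are the positively oriented straight lattice paths between consecutive grid points. Its \emph{faces} are the rectangles bounded by four sides, and its \emph{mesh} is the least length of a side.

(ii) A loop is \emph{carried} by a grid if it is a concatenation of sides, in either orientation, none of which is used twice.
\end{Definition}

All $k$-grids define the same abstract graph, whose set of sides we denote by $\mathscr I$. A function on $G^{\mathscr I}$ is called \emph{gauge invariant} if it is invariant under the gauge transformations of this graph.

\begin{Remark}
Every rectangle is carried by a $2$-grid whose mesh is its shorter side length. The dilation of a fixed self-avoiding loop by an integer $j$ is carried by a grid with fixed $k$ and mesh $j$. Such a loop need not be planar.
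\end{Remark}

\subsection{The Feynman-Kac formula and semigroup domination}\label{semi}

Fix an irreducible subrepresentation $\rho$ of $\IC^N$, of dimension $n$. We write
\[
h_\gamma:=\rho(U_\gamma),\qquad V:=c_\rho\kappa/\beta,
\]
and equip the $n\times n$ matrices with $\langle A,B\rangle:=n^{-1}\tr A^*B$ and the corresponding norm $|A|\leq\|A\|$.

Choose one coordinate axis as time, and let $X_t$ be the restriction of $U$ to the slice $\{t\}\times\IZ^{d-1}$. Fix $u,v\in\IZ^{d-1}$. A \emph{section} is a continuous matrix-valued function $\Psi$ of finitely many variables of a slice, which transforms into $\rho(g_u)\Psi\rho(g_v)^{-1}$ under a gauge transformation $g$. Examples are $h_\gamma$, for a path $\gamma$ from $u$ to $v$, and averages of such holonomies. The inverse parallel transport along the process $X$ is
\[
\pa_t^{-1}A:=h_{[0,t]\times\{u\}}\,A\,h_{[0,t]\times\{v\}}^{-1}.
\]

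\begin{Proposition}\label{FK}
There are a Hilbert space $\HH$ containing the sections, and a self-adjoint operator $0\leq P\leq1$ in $\HH$, such that for all sections $\Psi,\Psi'$ and all integers $t\geq0$,
\begin{equation}\label{fk}
\langle\Psi,P^t\Psi'\rangle_{\HH}=\IE\big\langle\Psi(X_0),\pa_t^{-1}\Psi'(X_t)\big\rangle .
\end{equation}
\end{Proposition}

This is the Osterwalder-Seiler construction, written as a discrete time version of the formula of \cite{GMT}. Its proof is recalled in the appendix. If $h$ is the holonomy of a segment of length $\ell$, then $\langle h,P^th\rangle_\HH$ is the expectation of $n^{-1}\tr h_\gamma$ for an $\ell\times t$ rectangle $\gamma$.

Let $x:=X_0$, and let $y$ be the slice $X_1$ after the gauge transformation on that slice which makes all temporal variables between times $0$ and $1$ equal to $\mathbf 1$. Then $x_e^{-1}y_e$ is the holonomy of a plaquette, the pairs $(x,y)$ and $(y,x)$ have the same law, and
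\begin{equation}\label{form}
\langle\Psi,(1-P)\Psi\rangle_\HH=\tfrac12\,\IE|\Psi(y)-\Psi(x)|^2 .
\end{equation}

We next explain how a potential appears.

\begin{Definition}
Let $e$ be an edge of $\IZ^d$ and $R\in\mathbb N$. The \emph{disc} $D_e$ consists of the translates $e+z$ with $z\perp e$ and $|z|_\infty\leq R$. The \emph{box} $B_e$ consists of all edges whose two endpoints are endpoints of translates $e+z$ with $z\perp e$ and $|z|_\infty\leq R+1$.
\end{Definition}

For a real positive semidefinite matrix $S=(S_{ab})$ we set
\[
S^\pi:=-\tfrac12\sum_{a,b}S_{ab}\,\pi(T_a)\pi(T_b)\geq0.
\]

\begin{Proposition}\label{dom}
Let $R\to\infty$ sufficiently slowly. Consider a bounded number of edge-disjoint straight segments $I$ of length at most $K\beta$, and a set $\Gamma$ consisting of all but $O(R)$ of their edges. Assume that for $e\in\Gamma$ the disc $D_e$ contains no other edge of the segments, and does not meet $B_{e'}$ for any $e'\in\Gamma\setminus\{e\}$. Let $\GG$ be generated by the variables outside $\bigcup_{e\in\Gamma}D_e$.

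Then the $U_I$ are independent given $\GG$. Moreover, there are $\GG$-measurable $b_e\in G$ and $S_e\geq0$ such that for every irreducible $\pi$,
\begin{equation}\label{poe}
\IE[\pi(U_I)\mid\GG]=\e^{-c_\pi\kappa|I|/(2\beta)}\prod_{e\in I}\e^{-S_e^\pi}\pi(b_e)+o(1)\quad\text{in }L^1,
\end{equation}
where the product is ordered along $I$.
\end{Proposition}

The right hand side of (\ref{poe}) is a parallel transport combined with the path ordered exponential of a matrix potential, and this potential is bounded from below by $c_\pi\kappa/(2\beta)$. As in \cite{GMT}, it follows that
\begin{equation}\label{kato}
\big\|\IE[\pi(U_I)\mid\GG]\big\|\leq\e^{-c_\pi\kappa|I|/(2\beta)}+o(1),
\end{equation}
again with an error that tends to zero in $L^1$. Apply this to the two temporal segments in (\ref{fk}). Their discs contain only temporal edges, so $\Psi(X_0)$ and $\Psi(X_t)$ are $\GG$-measurable. We obtain
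\begin{equation}\label{upper}
\langle\Psi,P^t\Psi\rangle_\HH\leq\e^{-Vt}\|\Psi\|_\HH^2+o(1)
\quad\text{if } |u-v|\to\infty,\ t\leq K\beta,\ |\Psi|\leq1 .
\end{equation}

\subsection{The limit theorem}\label{limit}

\begin{Theorem}\label{main}
Fix $k\geq2$ and a continuous gauge invariant function $F$ on $G^{\mathscr I}$. For $k$-grids whose mesh tends to infinity and whose sides have length at most $K\beta$, one has
\[
\IE\,F\big((U_I)_{I\in\mathscr I}\big)=\int_{G^{\mathscr I}}F(g)\prod_{I\in\mathscr I}p_{\kappa|I|/\beta}(\Id g_I)+o(1).
\]
\end{Theorem}

\subsection{Application to Wilson loops}\label{appl}

\begin{Theorem}\label{wilson}
Fix $k\geq2$ and an irreducible unitary representation $\pi$. For loops $\gamma$ of arbitrary length, carried by $k$-grids whose mesh tends to infinity, one has
\[
\IE\Big[\frac{\tr\pi(U_\gamma)}{\dim\pi}\Big]=\exp\Big(-\frac{c_\pi\kappa\,|\gamma|}{2\beta}\Big)+o(1).
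\]
\end{Theorem}

\begin{proof}
We may assume that $\pi$ is nontrivial and, passing to a subsequence, that $|\gamma|/\beta$ is bounded or tends to infinity.

In the first case, move the grid coordinates outside the bounding box of $\gamma$ so that all sides have length $O(\beta)$. Each side occurs at most once in $\gamma$, so the claim follows from Theorem \ref{main} and the definition of $p_t$.

In the second case, for every $K$ the loop eventually contains a segment of length $\lfloor K\beta\rfloor$ whose discs meet $\gamma$ only in their central edges. By (\ref{kato}), the modulus of the left hand side is at most $\e^{-c_\pi\kappa K/2}+o(1)$. Hence both sides tend to zero.
\end{proof}

\begin{Remark}
1. For the defining representation of $SU(N)$ one has $c_\pi=(N^2-1)/N$, which gives the formula in the introduction. For $d=4$, the constant $\kappa$ is the constant $C_{GFF}$ of \cite{GS}.

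2. Theorem \ref{main} also gives the limits of expectations of products of Wilson loops, including loops that share sides.

3. As in \cite{Ch,Cao}, the error is additive. Thus for $|\gamma|\gg\beta$ we only learn that the expectation is small, and nothing is asserted about confinement. In contrast to those papers, we obtain no rate of convergence, we use periodic boundary conditions, and the number of corners has to stay bounded.
\end{Remark}

\section{Proof of Theorem \ref{main}}\label{proofs}

\subsection{Gaussian domination and short loops}

Let $A$ be a finite set of edges of a slice. We call a function $f$ on $\IM^A$ \emph{multi-affine} if it is real affine in each variable. For $S\subset A$, let $\nabla_Sf$ be the array of its mixed derivatives, one derivative being taken in each variable $e\in S$, in the directions of an orthonormal basis of $\IM$. The array has $\nu^{|S|}$ entries, where $\nu:=2N^2$. Scalar products of arrays are summed over the entries.

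\begin{Lemma}\label{gd}
\emph{(i)} For every plaquette $p$ and $j\in\mathbb N$ one has $\IE\|U_{\partial p}-\mathbf 1\|^j\leq C_j\beta^{-j/2}$.

\emph{(ii)} Let $f_x$ be a multi-affine map from $\IM^A$ to the $n\times n$ matrices, depending continuously on a parameter $x\in G^A$. Then
\begin{equation}\label{gdi}
\sum_{S\subset A}\beta^{-|S|}\,\IE\re\big\langle\nabla_Sf_x(y),\nabla_Sf_y(x)\big\rangle\geq0 .
\end{equation}
\end{Lemma}

\begin{proof}
The map $\Phi(x):=\bigoplus_j(\beta^j/j!)^{1/2}x^{\otimes j}$ from $\IM^A$ to Fock space satisfies $(\Phi(x),\Phi(y))=\e^{\beta(x,y)}$. By Lemma \ref{rp}, every continuous map $\xi$ from $G^A$ to Fock space satisfies
\[
\IE\big[(\xi(x),\xi(y))\,\e^{-\beta(x,y)}\big]\geq0.
\]

(i) Take $A=\{e\}$, $B\in\IM$ and $\xi(x)=\e^{-\beta(B,x)}\Phi(x+B)-\Phi(x)$. This gives
\[
2\,\IE\cosh\big(\beta(B,y_e-x_e)\big)\leq1+\e^{\beta(B,B)}.
\]
Now let $\beta^{1/2}B$ run through an orthonormal basis of $\IM$.

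(ii) It suffices to treat real-valued $f_x$. Take $\xi(x)=f_x(\beta^{-1}\nabla)\Phi(x)$, where the derivatives act on $\Phi$ only. For multi-affine $f$ and $g$ one has
\[
f(\beta^{-1}\nabla_x)\,g(\beta^{-1}\nabla_y)\,\e^{\beta(x,y)}=\e^{\beta(x,y)}\sum_{S\subset A}\beta^{-|S|}\big(\nabla_Sf(y),\nabla_Sg(x)\big).
\]
Indeed, this is immediate when $A$ has one element, and both sides factorize for products of affine functions of the single variables. This proves (\ref{gdi}).
\end{proof}

Let $\gamma$ be a random self-avoiding path from $u$ to $v$ in the slice, of length at most $K\beta$. Its probability and expectation are denoted by $\mathbf P$ and $\mathbf E$. Put
\[
\Psi:=\mathbf E\,h_\gamma,\qquad p(S):=\mathbf P(S\subset\gamma),\qquad p(e):=p(\{e\}).
\]
Replacing inverses by adjoints, and $\rho$ by compression to the corresponding subspace, we extend $\Psi$ to a multi-affine function. At $G$-valued arguments, each entry of $\nabla_S\Psi$ has norm at most $p(S)$. If $\gamma'$ is an independent copy of $\gamma$, then $p(S)^2$ is the probability that $S\subset\gamma\cap\gamma'$. Hence, for every set $\NN$ of edges,
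\begin{equation}\label{far}
\sum_{S\not\subset\NN}\Big(\frac\nu\beta\Big)^{|S|}p(S)^2
\leq\frac\nu\beta\Big(1+\frac\nu\beta\Big)^{K\beta}\,\mathbf E\,\big|(\gamma\cap\gamma')\setminus\NN\big|
\leq\frac C\beta\sum_{e\notin\NN}p(e)^2 .
\end{equation}
Apply (\ref{gdi}) to $f_x=\Psi-\Psi(x)$. The term $S=\emptyset$ equals $-\IE|\Psi(y)-\Psi(x)|^2$. So (\ref{form}) and (\ref{far}) with $\NN=\emptyset$ give
\begin{equation}\label{crude}
\langle\Psi,(1-P)\Psi\rangle_\HH\leq\frac C\beta\sum_ep(e)^2 .
\end{equation}

From now on, $\sigma(z,z')$ denotes the path from $z$ to $z'$ which adjusts the coordinates one after another, in increasing order of their indices.

\begin{Lemma}\label{short}
If a loop $\gamma$ consists of $j$ straight segments and lies in a cube of side $r\leq\beta$, then $\IE|h_\gamma-\mathbf 1|^2\leq Cj^2r^{4/3}/\beta$.
\end{Lemma}

\begin{proof}
Join each corner of $\gamma$ to a fixed vertex of the cube by a path $\sigma$. This writes $U_\gamma$ as a product of at most $(d-1)j$ conjugates of holonomies of rectangles in the cube. So it suffices to consider an $\ell\times t$ rectangle with $\ell,t\leq r$. For this loop the left hand side equals
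\[
D(\ell,t):=2\langle h,(1-P^t)h\rangle_\HH,
\]
where $h$ is the holonomy of the segment from $u=0$ to $v=(\ell,0)$. We use $1-P^t\leq t(1-P)$ for both choices of the time axis, and then Lemma \ref{gd} (i). This gives Seiler's bound $D(\ell,t)\leq C\ell t/\beta$.

Let $m:=\lceil r^{1/3}\rceil$ and let $s$ be uniform on $\{0,\dots,m-1\}^{d-2}$. Consider the random path that follows $\sigma(0,(0,s))$, runs straight to $(\ell,s)$, and returns along $\sigma((\ell,0),(\ell,s))$ to $v$. Since $d\geq4$, it satisfies $\sum_ep(e)^2\leq C(m+\ell/m^2)$. It differs from the straight segment by at most $d-2$ rectangles of area at most $\ell m$, so its average holonomy $\Psi$ satisfies $\|\Psi-h\|_\HH^2\leq C\ell m/\beta$. By (\ref{crude}),
\[
D(\ell,t)\leq4t\langle\Psi,(1-P)\Psi\rangle_\HH+4\|\Psi-h\|_\HH^2\leq Cr^{4/3}/\beta.\qedhere
\]
\end{proof}

We write $A\approx A'$ if $\IE|A-A'|^2\to0$. By Lemma \ref{short}, one has $h_\gamma\approx h_{\gamma'}$ whenever $\gamma$ and $\gamma'$ have the same endpoints, consist of $O(\log\beta)$ segments, and lie in a cube of side $O(\beta^{3/5})$.

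\subsection{Proof of Proposition \ref{dom}}

We first fix $R$ and a single edge $e$, which we may take to be the temporal edge from time $0$ to time $1$ over $0\in\IZ^{d-1}$. Let $\IE'$ denote expectation conditional on the variables outside $D_e$, and put
\[
\Theta:=\sum_{p\subset B_e}\|U_{\partial p}-\mathbf 1\|.
\]
Then $\Theta\leq C_R$, and $\IE\Theta^j\leq C_{j,R}\beta^{-j/2}$ by Lemma \ref{gd} (i). The holonomy of any loop in $B_e$ of length at most $C_R$ is within $C_R\Theta$ of $\mathbf 1$.

Write $g_z$ for the variable of the temporal edge over $z$, so that $g_0=U_e$. The conditional density is proportional to $\e^{-\beta H}$, where
\[
H=-\sum_{zz'}\re\tr W_{zz'},\qquad W_{zz'}:=g_z\,(X_1)_{zz'}\,g_{z'}^{-1}\,x_{zz'}^{-1},
\]
and the sum runs over the edges of $\IZ^{d-1}$ which meet $[-R,R]^{d-1}$.

Let $f$ minimize $\sum_{zz'}(f(z)-f(z'))^2$ among the functions supported in $[-R,R]^{d-1}$ with $f(0)=1$, and denote the minimum by $1/\kappa_R$. By Dirichlet's principle, $\kappa_R\nearrow\kappa$. Let $k_z$ be the holonomy of $\sigma(0,z)$ in the slice $x$. For a unit vector $T\in\mathfrak g$, let $L$ be the generator of the flow
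\[
g_z\longmapsto\exp\big(\tau f(z)\,k_z^{-1}Tk_z\big)\,g_z .
\]
This flow preserves Haar measure, because the $k_z$ are fixed by the conditioning. It maps $W=W_{zz'}$ to $\e^{\tau A}W\e^{-\tau B}$, where
\[
A=f(z)\,k_z^{-1}Tk_z,\qquad B=f(z')\,k_z^{-1}\lambda T\lambda^{-1}k_z,\qquad\lambda:=k_zx_{zz'}k_{z'}^{-1}.
\]
Both $W$ and $\lambda$ are within $C_R\Theta$ of $\mathbf 1$. Therefore
\[
-L^2\re\tr W=-\re\tr(A^2W-2AWB+WB^2)\leq(f(z)-f(z'))^2+C_R\Theta ,
\]
and so $L^2H\leq1/\kappa_R+C_R\Theta$.

Let $k$ be the holonomy of a fixed shortest path in $B_e\setminus D_e$ with the same endpoints as $e$. Let $\xi$ be the orthogonal projection of $g_0k^{-1}$ onto $\mathfrak g$, and let $\bar\xi$ and $\Sigma$ be its conditional mean and covariance. We have
\[
L(T,\xi)=(T,Tg_0k^{-1})\geq1-C_R\Theta.
\]
Integration by parts gives
\[
\IE'L(T,\xi)=\IE'\big[(T,\xi-\bar\xi)\,\beta LH\big],\qquad \IE'(\beta LH)^2=\beta\,\IE'L^2H .
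\]
The Cauchy-Schwarz inequality now yields the Cram\'er-Rao bound
\begin{equation}\label{cr}
\beta\,\Sigma\geq(\kappa_R-C_R\IE'\Theta)\,\mathbf 1 .
\end{equation}

The square of an element of $\mathfrak g$ is Hermitian, hence orthogonal to $\mathfrak g$. So $\xi$ agrees with $\log(g_0k^{-1})$ up to a third order error when $g_0k^{-1}$ is near $\mathbf 1$. By compactness,
\[
\big\|\pi(g_0k^{-1})-\mathbf 1-\pi(\xi)-\tfrac12\pi(\xi)^2\big\|\leq C_\pi C_R\Theta^3
\]
holds everywhere. Put $b_e:=\e^{\bar\xi}k$. Taking conditional expectations and using Jensen's inequality, we get
\[
\big\|\IE'\pi(U_e)-\e^{-\Sigma^\pi}\pi(b_e)\big\|\leq C_\pi C_R\,\IE'\Theta^3 .
\]
Let $S_e$ be the positive part of $\Sigma-\kappa/\beta$. By (\ref{cr}), $\Sigma$ and $\kappa/\beta+S_e$ differ by at most $(\kappa-\kappa_R+C_R\IE'\Theta)/\beta$. Consequently,
\begin{equation}\label{one}
\beta\,\IE\big\|\IE'\pi(U_e)-\e^{-c_\pi\kappa/(2\beta)}\e^{-S_e^\pi}\pi(b_e)\big\|\leq C_\pi\big(\kappa-\kappa_R+C_R\beta^{-1/2}\big).
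\end{equation}
The right hand side tends to zero if $R\to\infty$ sufficiently slowly.

Now consider all $e\in\Gamma$. Every plaquette that meets $D_e$ lies in $B_e$, and so meets no other disc. Thus the discs are independent given $\GG$, with the conditional laws just considered. The variables $b_e$ and $S_e$ depend only on $B_e\setminus D_e$, so they are $\GG$-measurable. For the $O(R)$ edges of the segments outside $\Gamma$ put $b_e:=U_e$ and $S_e:=0$. All factors are contractions, so summing (\ref{one}) over $O(\beta)$ edges proves (\ref{poe}). \hfill$\blacksquare$

\subsection{The lower bound for rectangles}

Let $v-u=(\ell,z)\in\IZ\times\IZ^{d-2}$, where
\[
\ell\to\infty,\qquad \ell\leq K\beta,\qquad 0\leq z_i\leq2\min(\ell,\beta^{3/5}).
\]
Let $w=2^J$ be the largest power of two not exceeding $\min(\ell/8,\beta^{3/5})$. Then $w\to\infty$ and $\ell/w^2\to0$.

For $s\in\IZ^{d-2}$, let $h_s$ be the holonomy of the path which follows $\sigma(u,u+(0,s+z))$, runs straight to $v+(0,s)$, and returns along $\sigma(v,v+(0,s))$ to $v$. Let $\bar\Psi$ be the average of $h_s$ over $s\in\{w,\dots,2w-1\}^{d-2}$. The first step is a converse of (\ref{upper}) for this section.

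\medskip
Claim (i): \emph{For $t\leq K\beta$ one has $\langle\bar\Psi,P^t\bar\Psi\rangle_\HH\geq\e^{-Vt}\|\bar\Psi\|_\HH^2-o(1)$.}

\medskip
\emph{Proof}: Fix $\eta>0$ and take the random path of Lemma \ref{paths}, which passes through the points $Y_j$. Write $Y_J=(Y^1,s)$. We define a random path $\gamma$ from $u$ to $v$ in three parts:
\begin{itemize}
\item It follows the path of Lemma \ref{paths}, translated by $u$, up to $u+Y_J$.
\item It follows $\sigma$ to $u+Y_J+(0,z)$, and then runs straight to $v+(-Y^1,s)$.
\item It goes to $v$ along the first part, reflected in the first coordinate, translated and reversed.
\end{itemize}
Since $z_i\geq0$ and $Y^1<\ell/4$, this path is self-avoiding for large $\beta$, and its length is at most $C\beta$. Lemma \ref{short}, applied at both ends, shows that $h_\gamma\approx h_s$. Thus $\Psi:=\mathbf E h_\gamma\approx\bar\Psi$.

The middle part has length at most $C\ell$, and it contains a given edge with probability at most $w^{-(d-2)}$. Its contribution to $\sum p(e)^2$ is therefore $O(\ell/w^2)=o(1)$. Let $\NN$ be the set of edges within a large fixed distance of $u$ or $v$, the distance depending on $\eta$. Then for large $\beta$,
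\begin{equation}\label{en}
\sum_{e\in\NN}p(e)^2\leq2\kappa+2\eta,\qquad\sum_{e\notin\NN}p(e)^2\leq C\eta .
\end{equation}
In the rest of this proof, the constants in $O(\cdot)$ may depend on $\eta$, while $C$ does not.

Let $\Lambda_x$ be the affine map which leaves the variables outside $\NN$ unchanged, and which projects the variable $e\in\NN$ orthogonally onto the affine tangent space $x_e+x_e\mathfrak g$. We apply (\ref{gdi}) to the multi-affine functions
\[
f_x:=\Psi\circ\Lambda_x-\Psi(x).
\]
Put $\Theta:=\sum_{e\in\NN}\|y_e-x_e\|$. This variable is bounded, and $\IE\Theta^j=O(\beta^{-j/2})$. As $G$ is a compact submanifold of $\IM$, the points $\Lambda_xy$ and $y$ differ only on $\NN$, and there by $O(\Theta^2)$.

Let $\Delta:=\Psi(y)-\Psi(x)$. Then $f_x(y)=\Delta+O(\Theta^2)$ and $f_y(x)=-\Delta+O(\Theta^2)$. By (\ref{crude}) and (\ref{en}) we have $\IE|\Delta|^2=O(\beta^{-1})$, so the term $S=\emptyset$ in (\ref{gdi}) is $-\IE|\Delta|^2+O(\beta^{-3/2})$. For the other terms we use the Cauchy-Schwarz inequality and the symmetry in $x$ and $y$. This gives
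\begin{equation}\label{sum}
\IE|\Delta|^2\leq\sum_{S\neq\emptyset}\beta^{-|S|}\,\IE|\nabla_Sf_x(y)|^2+O(\beta^{-3/2}).
\end{equation}
Each entry of $\nabla_Sf_x(y)$ has norm at most $p(S)(1+O(\Theta^2))$. By (\ref{far}) and (\ref{en}), the sets $S\not\subset\NN$ contribute at most $C\eta/\beta$ for large $\beta$. The sets $S\subset\NN$ with $|S|\geq2$ contribute $O(\beta^{-2})$.

It remains to consider $S=\{e\}$ with $e\in\NN$. Because of the projection, only tangential derivatives occur:
\[
|\nabla_{\{e\}}f_x(y)|^2=\sum_a\big|\partial_e\Psi(\Lambda_xy)[x_eT_a]\big|^2=\sum_a\big|\partial_e\Psi(y)[y_eT_a]\big|^2+O(\Theta).
\]
Recall that $y$ has the same law as $x$. Suppose that $e$ is near $u$. If $e\in\gamma$, then
\[
\partial_eh_\gamma[x_eT_a]=\pm\rho(k_\gamma T_ak_\gamma^{-1})\,h_\gamma,
\]
where $k_\gamma$ is the holonomy of $\gamma$ up to the terminal vertex of $e$, and the sign records the direction in which $e$ is traversed. Only boundedly many such initial pieces occur. By Lemma \ref{gd} (i), we may replace $k_\gamma$ by the holonomy $k$ of a fixed one of them, with an error that tends to zero in $L^2$. For large $\beta$, the event $e\in\gamma$ and the sign are independent of $s$. Since $h_\gamma\approx h_s$, it follows that
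\[
\partial_e\Psi[x_eT_a]\approx\alpha_e\,\rho(kT_ak^{-1})\,\bar\Psi\qquad\text{with a number }|\alpha_e|\leq p(e).
\]
Summing over $a$, we find
\[
\IE|\nabla_{\{e\}}f_x(y)|^2\leq c_\rho\,p(e)^2\,\|\bar\Psi\|_\HH^2+o(1).
\]
If $e$ is near $v$, the same argument applies with multiplication from the right.

Combining (\ref{form}), (\ref{en}) and (\ref{sum}), we obtain for large $\beta$
\[
\langle\Psi,(1-P)\Psi\rangle_\HH\leq V\|\Psi\|_\HH^2+C\eta/\beta .
\]
By convexity, $P^t\geq(1-V)^t-t(1-V)^{t-1}(1-P-V)$. Hence
\[
\langle\Psi,P^t\Psi\rangle_\HH\geq(1-V)^t\|\Psi\|_\HH^2-C\eta.
\]
As $\Psi\approx\bar\Psi$ and $\eta$ is arbitrary, the claim follows.

\medskip
For the next two claims let $u=0$ and $z=0$. Then $h_0$ is the holonomy of the straight segment from $u$ to $v$.

\medskip
Claim (ii): \emph{One has $\|\bar\Psi\|_\HH^2\leq\e^{-V\ell}+o(1)$ and $\langle h_0,\bar\Psi\rangle_\HH\geq\e^{-V\ell}-o(1)$.}

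\medskip
\emph{Proof}: The number $\langle h_s,h_{s'}\rangle_\HH$ is the expectation of a Wilson loop formed by two parallel segments of length $\ell$, joined at both ends by translates of the same path from $s$ through $0$ to $s'$. Let $\varphi$ be the holonomy of this connecting path, and take the direction of the long segments as the new time axis. Then (\ref{fk}) gives
\[
\langle h_s,h_{s'}\rangle_\HH=\langle\varphi,P^\ell\varphi\rangle,
\]
where the right hand side refers to sections with endpoints $s$ and $s'$.

For all but a vanishing fraction of the pairs in $\{w,\dots,2w-1\}^{d-2}$ we have $|s-s'|\geq w^{1/2}$. So the first assertion follows from (\ref{upper}).

For the second, consider the endpoints $0$ and $s\in\{w,\dots,2w-1\}^{d-2}$. In the new slice their difference is $(s_1,\dots,s_{d-2},0)$, which satisfies the hypotheses of Claim (i). All paths in the corresponding average lie in a cube of side $O(\beta^{3/5})$, so this average is $\approx\varphi$ by Lemma \ref{short}. Since $|\varphi|=1$, Claim (i) gives $\langle h_0,h_s\rangle_\HH\geq\e^{-V\ell}-o(1)$, uniformly in $s$.

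\medskip
Claim (iii): \emph{If $\gamma$ is an $\ell\times t$ rectangle with $\ell\to\infty$ and $\ell,t\leq K\beta$, then}
\[
\IE\big[n^{-1}\tr h_\gamma\big]\geq\e^{-V(\ell+t)}-o(1).
\]

\emph{Proof}: Put $q:=\e^{-Vt}$. By (\ref{upper}) at time $2t$ and Claim (i) at time $t$,
\[
\|(P^t-q)\bar\Psi\|_\HH^2=\langle\bar\Psi,P^{2t}\bar\Psi\rangle_\HH-2q\langle\bar\Psi,P^t\bar\Psi\rangle_\HH+q^2\|\bar\Psi\|_\HH^2\leq o(1).
\]
So $\bar\Psi$ is an approximate eigenvector of $P^t$. Expanding $\langle h_0-\bar\Psi,P^t(h_0-\bar\Psi)\rangle_\HH\geq0$ and using Claim (ii), we arrive at
\[
\langle h_0,P^th_0\rangle_\HH\geq2q\langle h_0,\bar\Psi\rangle_\HH-q\|\bar\Psi\|_\HH^2-o(1)\geq q\,\e^{-V\ell}-o(1),
\]
which is the claim.

\subsection{Proof of Theorem \ref{main} for general grids}

Let $R\to\infty$ sufficiently slowly, and more slowly than the mesh. Let $\Gamma$ consist of those edges of the sides whose distance from the grid points exceeds $2R+2$. Then Proposition \ref{dom} applies to the family of all sides. Put
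\[
t_I:=\kappa|I|/\beta,\qquad a_I^\pi:=\prod_{e\in I}\e^{-S_e^\pi}\pi(b_e),\qquad b_I:=\prod_{e\in I}b_e .
\]
The $t_I$ are bounded and the $a_I^\pi$ are contractions. We will show that the excess potential $S$ is negligible and that the connection $b$ is asymptotically flat.

Consider a face with boundary $I_1I_2I_3^{-1}I_4^{-1}$, and an irreducible subrepresentation $\rho$ of $\IC^N$. Let
\[
A:=a_{I_1}^\rho a_{I_2}^\rho(a_{I_3}^\rho)^*(a_{I_4}^\rho)^*.
\]
If the face is an $\ell\times t$ rectangle, then by (\ref{poe}) and conditional independence its Wilson loop has expectation $\e^{-V(\ell+t)}\,\IE[n^{-1}\tr A]+o(1)$. The exponential factor is bounded away from zero, so Claim (iii) implies $\IE[n^{-1}\re\tr A]\geq1-o(1)$. As $A$ is a contraction,
\begin{equation}\label{flat}
\IE|A-\mathbf 1|^2\leq2-2\,\IE[n^{-1}\re\tr A]\to0 .
\end{equation}

Every side belongs to a face. Taking determinants in (\ref{flat}), we see that for all $I$,
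\[
\exp\Big(-\sum_{e\in I}\tr S_e^\rho\Big)=|\det a_I^\rho|\to1\quad\text{in probability.}
\]
The sum of $\tr S_e^\rho$ over a decomposition of $\IC^N$ into irreducibles equals $\frac12\tr S_e$. Hence $\sum_{e\in I}\tr S_e\to0$ in probability. It follows that $a_I^\pi-\pi(b_I)\to0$ in probability for \emph{every} irreducible $\pi$. Thus (\ref{poe}) becomes
\begin{equation}\label{heat}
\IE[\pi(U_I)\mid\GG]=\e^{-c_\pi t_I/2}\pi(b_I)+o(1)\quad\text{in }L^1 .
\end{equation}
Furthermore, (\ref{flat}) shows that the holonomy of $b=(b_I)$ around each face tends to $\mathbf 1$ in probability. Choose a gauge in which $b_I=\mathbf 1$ on a spanning tree of the grid. The faces generate the fundamental group of the grid, so in this gauge all $b_I$ tend to $\mathbf 1$ in probability.

For a continuous function $F$ on $G^{\mathscr I}$ define
\[
QF(b):=\int F\big((g_Ib_I)_{I}\big)\prod_Ip_{t_I}(\Id g_I).
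\]
If $F$ is a product of matrix coefficients of irreducible representations, one for each side, then (\ref{heat}) and conditional independence give
\[
\IE\,F((U_I)_I)=\IE\,QF(b)+o(1).
\]
By the Peter-Weyl theorem this extends to all continuous $F$. For fixed $F$, the functions $QF$ are equicontinuous. If $F$ is gauge invariant then so is $QF$, because $p_t$ is invariant under conjugation. In this case $QF(b)-QF(\mathbf 1)\to0$ in probability, which proves the theorem. \hfill$\blacksquare$

\appendix

\section{Appendix}

We first prove the positivity statements used above, following \cite{Lu,OS}.

\begin{Lemma}\label{rp}
Let $A$ be a finite set of edges of a slice, and let $k$ be a continuous real positive semidefinite kernel on $G^A$. Then
\[
\IE\Big[k(x,y)\exp\Big(-\beta\sum_{e\in A}(x_e,y_e)\Big)\Big]\geq0 .
\]
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{rp} and Proposition \ref{FK}]
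Work on the torus of side $L$. Let $M(x)$ be the Boltzmann weight of the plaquettes within a slice, and let $\mathscr T$ be the operator with kernel
\[
\mathscr T(x,y)=M(x)^{1/2}\exp\Big(\beta\sum_e(x_e,y_e)\Big)M(y)^{1/2}.
\]
It is positive semidefinite and commutes with the projection $\Pi$ onto the gauge invariant functions. In temporal gauge, the slices at times $0,\dots,t$, where $t<L$, have the joint density
\[
Z^{-1}\,\mathscr T(x_0,x_1)\cdots\mathscr T(x_{t-1},x_t)\,(\mathscr T^{L-t}\Pi)(x_t,x_0).
\]
For $t=1$, the quantity in Lemma \ref{rp} is therefore the integral of a product of real positive semidefinite kernels, and so it is nonnegative. This inequality survives the limit $L\to\infty$.

Denote the right hand side of (\ref{fk}) by $C_{\Psi,\Psi'}(t)$. Let $\phi_j$ be orthonormal gauge invariant eigenfunctions of $\mathscr T$, with eigenvalues $\tau_j>0$, which span the range of $\mathscr T\Pi$. On the torus,
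\[
C_{\Psi,\Psi'}(t)=Z^{-1}\sum_j\tau_j^L\,\big\langle\Psi\phi_j,(\mathscr T/\tau_j)^t\,\Psi'\phi_j\big\rangle_{L^2}.
\]
It follows that $\sum_{s,t}C_{\Psi_s,\Psi_t}(s+t+i)\geq0$ for $i=0,1$ and for all finitely supported sequences of sections $(\Psi_s)_{s\geq0}$. This holds first for large $L$, and then in the limit.

The form with $i=0$ defines $\HH$ by quotient and completion. The shift of sequences defines a symmetric operator $P$, which is nonnegative by the case $i=1$. Each $C_{\Psi,\Psi'}(t)$ is bounded in $t$, so iterating the Cauchy-Schwarz inequality gives $\|P\|\leq1$.
\end{proof}

In the next lemma the $Y_j$, $j\geq0$, are independent, and $Y_j$ is uniform on $\{2^j,\dots,2^{j+1}-1\}^{d-1}$. We refer to \cite{LP} for the standard facts on flows.

\begin{Lemma}\label{paths}
For every $\eta>0$ there are $m\geq1$ and a random infinite self-avoiding path $\gamma$ in $\IZ^{d-1}$, starting at $0$, with the following properties.

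\emph{(i)} One has $\sum_e\mathbf P(e\in\gamma)^2\leq\kappa+\eta$.

\emph{(ii)} The path begins with a piece in the half space $\mathbb H$ of points with first coordinate less than $2^m$. This piece takes finitely many values and is independent of $(Y_j)_{j\geq m}$. From its endpoint $Z$, the path follows $\sigma(Z,Y_m)$, $\sigma(Y_m,Y_{m+1}),\dots$. This continuation is nondecreasing in all coordinates and leaves $\mathbb H$ in its first step.
\end{Lemma}

\begin{proof}
First join $0,Y_0,Y_1,\dots$ by the paths $\sigma$. The resulting path is nondecreasing in all coordinates. The piece $\sigma(Y_{j-1},Y_j)$ has length at most $C2^j$, and contains a given edge with probability at most $2^{-(j-1)(d-2)}$. The squared $\ell^2$ norm of its mean flow is thus at most $C2^{-j(d-3)}$. Since $d\geq4$, the mean flow $\theta$ of the whole path is in $\ell^2$.

The difference between $\theta$ and the unit current flow from $0$ to infinity, which has energy $\kappa$, is a divergence free $\ell^2$ flow. Finitely supported divergence free flows are dense among these. Indeed, a divergence free $\ell^2$ flow orthogonal to all of them is a gradient, so its components are harmonic and square summable, hence zero. Thus there is a finitely supported divergence free $\zeta$ such that $\theta+\zeta$ has energy at most $\kappa+\eta$.

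Choose $m$ so that $\zeta$ is supported in $\mathbb H$. The path leaves $\mathbb H$ exactly once, from a point $Z$ determined by $Y_{m-1}$, and then continues as in (ii). The restriction of $\theta+\zeta$ to $\mathbb H$ is a finitely supported flow from $0$ to the law of $Z$. Remove its cycles and decompose it into paths. This gives a random self-avoiding path in $\mathbb H$ whose endpoint has the law of $Z$, and which uses each edge $e$ with probability at most $|(\theta+\zeta)(e)|$. Replace the initial piece by this path, sampled independently of $(Y_j)_{j\geq m}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly, N. Srivastava: \emph{Group synchronization on grids.} Math. Stat. Learn. 1 (2018).
\bibitem{Bal} T. Ba{\l}aban: \emph{Renormalization group approach to lattice gauge field theories. I.} Comm. Math. Phys. 109 (1987).
\bibitem{BCHZ} B. Bringmann, S. Cao, M. Hairer, W. Zhao: \emph{Construction of the 2D non-Abelian Yang-Mills-Higgs measure via stochastic quantisation.} arXiv:2611.03640.
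\bibitem{Cao} S. Cao: \emph{Wilson loop expectations in lattice gauge theories with finite gauge groups.} Comm. Math. Phys. 380 (2020); arXiv:2001.05627.
\bibitem{Ch} S. Chatterjee: \emph{Wilson loops in Ising lattice gauge theory.} Comm. Math. Phys. 377 (2020); arXiv:1811.09770.
\bibitem{FLV} M. P. Forsstr\"om, J. Lenells, F. Viklund: \emph{Wilson loops in finite Abelian lattice gauge theories.} arXiv:2001.07453.
\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer: \emph{Infrared bounds, phase transitions and continuous symmetry breaking.} Comm. Math. Phys. 50 (1976).
\bibitem{FS} J. Fr\"ohlich, T. Spencer: \emph{Massless phases and symmetry restoration in abelian gauge theories and spin systems.} Comm. Math. Phys. 83 (1982).
\bibitem{GS} C. Garban, A. Sep\'ulveda: \emph{Improved spin-wave estimate for Wilson loops in $U(1)$ lattice gauge theory.} arXiv:2107.04021.
\bibitem{GSp} C. Garban, T. Spencer: \emph{Continuous symmetry breaking along the Nishimori line.} J. Math. Phys. 63 (2022).
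\bibitem{GMT} B. G\"uneysu, O. Milatovic, F. Truc: \emph{Generalized Schr\"odinger semigroups on infinite graphs.} arXiv preprint (2013).
\bibitem{Guth} A. H. Guth: \emph{Existence proof of a nonconfining phase in four-dimensional $U(1)$ lattice gauge theory.} Phys. Rev. D 21 (1980).
\bibitem{Lu} M. L\"uscher: \emph{Construction of a selfadjoint, strictly positive transfer matrix for Euclidean lattice gauge theories.} Comm. Math. Phys. 54 (1977).
\bibitem{LP} R. Lyons, Y. Peres: \emph{Probability on trees and networks.} Cambridge University Press, 2016.
\bibitem{OS} K. Osterwalder, E. Seiler: \emph{Gauge field theories on a lattice.} Ann. Physics 110 (1978).
\bibitem{Se} E. Seiler: \emph{Upper bound on the color-confining potential.} Phys. Rev. D 18 (1978).
\bibitem{SY} B. Simon, L. G. Yaffe: \emph{Rigorous perimeter law upper bound on Wilson loops.} Phys. Lett. B 115 (1982).
\end{thebibliography}

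\end{document}
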